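\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\tw}{\mathrm{tw}}
\newcommand{\pw}{\mathrm{pw}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\sxc}{\mathrm{sxc}}
\newcommand{\psd}{\mathrm{rk}_{\mathrm{psd}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\newcommand{\dOr}{$d$-\textsc{Orientable Deletion}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Orientable Deletion without the SETH:\\ Tight Bounds for Semidefinite and Dynamic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \dOr\ one removes a cheapest set of vertices from a graph so that the rest
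has an orientation with in-degrees at most $d$. On graphs of pathwidth $\pw$,
dynamic programming needs about $(d+2)^{\pw}$ states. As for many other
problems, the evidence that this base is optimal rests on the SETH. We prove
bounds of this precision unconditionally for semidefinite programs, linear
programs and pure dynamic programs ($(\min,+)$ circuits). Our results are the
following:
\begin{itemize}
\item We determine the exact exponent in the lifting theorem of Lee, Raghavendra
and Steurer for positive semidefinite rank, more than doubling their lower
bound on it.
\item We prove the analogue of the SETH for semidefinite programs: for explicit
formulas with $n$ variables and $n^{O(1)}$ clauses, every semidefinite
formulation of weighted \textsc{Max-SAT} has size at least $2^{(1-\epsilon)n}$.
For linear programs, clauses of constant width suffice.
\item We show that on pathwidth the optimal base in all three models is exactly
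$d+2$ for \dOr, $2$ for \textsc{Vertex Cover} and $3$ for
\textsc{Dominating Set}.
\item We show that treewidth is strictly harder. For pure dynamic programs the
optimal base becomes exactly $\binom{d+2}{2}+1$ for \dOr\ and $4$ for
\textsc{Dominating Set}. For linear programs it exceeds $d+2$ when $d\ge13$.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

A graph is $d$-orientable if it has an orientation in which no vertex receives
more than $d$ edges. \dOr\ asks for a cheapest set of vertices whose removal
leaves such a graph. The case $d=0$ is \textsc{Vertex Cover} and the case $d=1$
is \textsc{PseudoForest Deletion}. The natural algorithm on a path or tree
decomposition records, for each vertex of a bag, either its in-degree or the
fact that it is deleted. This gives $d+2$ states per vertex.

Is such an algorithm the best possible? This question has been asked for dozens
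of problems, and the usual answer is a reduction showing that a smaller base
would refute the Strong Exponential Time Hypothesis (SETH). An unconditional
answer for all algorithms would separate P from NP. We give an unconditional
answer for dynamic programming itself, and for the more powerful methods of
linear and semidefinite programming. In these models a program may depend on the
graph in an arbitrary way, and it need not follow any decomposition. It only has
to return the optimum for every choice of weights.

\subparagraph*{State of the art.} Tight bases under the SETH were first obtained
by Lokshtanov, Marx and Saurabh~\cite{LMS}, among them $2$ for
\textsc{Independent Set} and \textsc{Max Cut} and $3$ for
\textsc{Dominating Set}. Hanaka, Katsikarelis, Lampis, Otachi and
Sikora~\cite{HKLOS} proved the bound $d+2$ for \dOr. All of these hold for
pathwidth. For unweighted instances they are matched even on treewidth, by
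algorithms that use fast convolution at join nodes~\cite{BOO,vR,vRBR}.
Lampis~\cite{Lampis} has based many such bounds on a weaker hypothesis. The
question of foundations has become more pressing with the recent announcement of
a subexponential algorithm for CNF formulas of bounded width (see the account
in~\cite{WW}; nothing below depends on it).

The unconditional results that we know of do not identify these bases. Faenza,
Mu\~noz and Pokutta~\cite{FMP} obtained non-explicit sets of treewidth $w$ that
need linear programs of size about $2^{w/2}$ and semidefinite programs of size
about $2^{w/4}$. Aboulker et al.~\cite{AFHMS} proved a bound of $2^{\Omega(w)}$
for linear formulations of correlation polytopes in proper minor-closed classes.
For pure dynamic programs, Korhonen~\cite{Korhonen} proved a bound of
$2^{\Omega(w)}$ for \textsc{Independent Set} on all graphs of bounded degree,
and Kluk and Nederlof~\cite{KN} proved superexponential bounds for connectivity
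problems. Komarath, Pandey and Rahul~\cite{KPR} found the exact monotone
arithmetic complexity of the homomorphism polynomials of a fixed graph.

The main tool against general semidefinite programs is the lifting theorem of
Lee, Raghavendra and Steurer~\cite{LRS}. Suppose that writing a fixed function
as a sum of squares requires squaring polynomials of degree $\rho$. They show
that its pattern matrix, with pointers of range $q$, has positive semidefinite
rank between roughly $q^{(\rho-1)/2}$ and $q^{\rho}$. Two factors of two in the
exponent separate this from a tight base. One is the gap just stated. The other
is that the usual hard functions of $k$ variables only have $\rho\approx k/2$ or
less, and for quadratic functions on the Boolean cube this is
unavoidable~\cite{FSP}.

\subparagraph*{Our contribution.} We remove both losses. First, we show that the
exponent in the lifting theorem is exactly $\rho$ (Theorem~\ref{thm:lift} and
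Corollary~\ref{cor:lift}).

Second, we construct sums of functions of bounded arity, on $k$ variables over a
large alphabet, for which $\rho\ge(1-\epsilon)k$. The idea is to hide each bit
of a Boolean hard function in a small set of variables. A function that misses
even one variable of the set is then almost invariant under an orthogonal
transformation that flips the bit. Together with lifting, this shows that no
semidefinite program for \textsc{Max-SAT} improves the base of the trivial one,
which lists all $2^n$ assignments (Theorem~\ref{thm:seth}).

Third, we transfer the bound to graphs. Semidefinite programs for \dOr\ cannot
have size $O^*((d+2-\epsilon)^{\pw})$, and hence neither can linear programs or
pure dynamic programs (Theorem~\ref{thm:pw}). The hard graphs are explicit and
have polynomial size in their width. We obtain the bases of \cite{LMS} for
\textsc{Independent Set}, \textsc{Max Cut} and \textsc{Dominating Set} in the
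same way.

Finally, we find a difference between pathwidth and treewidth that the SETH does
not see. The naive way to process a join node examines $\binom{d+2}{2}+1$
combinations per vertex. We show that no pure dynamic program has a smaller base
(Theorem~\ref{thm:tw}), and that for $d\ge13$ no linear program reaches the base
$d+2$ (Theorem~\ref{thm:twlp}). So the savings of fast convolution cannot be
reproduced in these models.

All our bounds concern exact solutions of weighted problems in the three models
above. They do not bound the running time of arbitrary algorithms. For $d\ge1$
we do not determine the exact base of linear or semidefinite programs on
treewidth.

\section{Definitions and Preliminaries}\label{sec:defs}

\subparagraph*{Graphs and Orientability.} We use the standard notions of path
and tree decompositions. The numbers $d$ and $\epsilon$ are fixed, and hidden
constants may depend on them. The notation $O^*$ hides polynomial factors in the
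size of the graph. We write $[q]=\{1,\dots,q\}$ and $\kappa_d=\binom{d+2}{2}+1$.

A \emph{deletion set} of $G=(V,E)$ is a set $K\subseteq V$ such that $G-K$ is
$d$-orientable. The polytope $P_d(G)\subseteq\R^V$ is the convex hull of the
incidence vectors of all deletion sets. We borrow the saturation gadget
of~\cite{HKLOS}. To \emph{saturate} a vertex $v$, add a new clique $K_{2d+1}$
and join $d$ of its vertices to $v$. The clique has an Eulerian orientation, and
its $d(2d+1)$ edges use up all of its capacity. So if $v$ and the clique are
kept, the $d$ joining edges point to $v$ and all other edges at $v$ point away
from it.

\subparagraph*{Linear and semidefinite programs.} For a polytope $P$, let
$\xc(P)$ be the least number of inequalities describing a polyhedron of which
$P$ is an affine image. Let $\sxc(P)$ be the least $R$ such that $P$ is an
affine image of an affine section of the cone of $R\times R$ positive
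semidefinite matrices. These are the sizes of the smallest linear and
semidefinite formulations of $P$. We have $\sxc(P)\le\xc(P)$, and neither number
increases on passing to a face or an affine image.

For a nonnegative matrix $M$, let $\psd(M)$ be the least $R$ such that
$M(x,y)=\tr(A_xB_y)$ for positive semidefinite $R\times R$ matrices $A_x,B_y$.
It is at most the number of rows of $M$.

\begin{lemma}[\cite{Yannakakis,FMPTW,GPT}]\label{lem:factor}
Let $M(x,y)=\ell_y(p_x)$, where the $p_x$ are points of a polytope $P$ and the
$\ell_y$ are affine functions that are nonnegative on $P$. Then
$\psd(M)\le\sxc(P)+1$, and $M$ is a sum of at most $\xc(P)+1$ nonnegative
matrices of rank one.
\end{lemma}

\subparagraph*{Pure dynamic programs.} A \emph{pure dynamic program} for $G$ is
a circuit with binary $\min$ and $+$ gates, whose inputs are the vertex weights
and the constant $0$. For all nonnegative weights it must output the minimum
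weight of a deletion set. Its size is the number of gates.

A \emph{derivation} at a gate is obtained by unfolding the circuit below the
gate into a tree, keeping one input at each $\min$ and both inputs at each $+$.
It \emph{produces} the vector in $\mathbb N^V$ that counts the leaves labelled
by each weight. The value of a gate is the least weight of a vector produced
there. The next lemma is standard; the formulation goes back to~\cite{MRC}.

\begin{lemma}\label{lem:dplp}
Suppose that a pure dynamic program of size $s$ for $G$ produces the set $B$ at
its output. Then $\conv(B)+\R_{\ge0}^V=P_d(G)+\R_{\ge0}^V$, and
$\xc(P_d(G))=O(s+|V|)$.
\end{lemma}
\begin{proof}
The two polyhedra are equal because every linear function has the same infimum
on both. Supersets of deletion sets are deletion sets, so $P_d(G)$ is the
intersection of this polyhedron with $[0,1]^V$.

It remains to describe $\conv(B)$. Send one unit of nonnegative flow from the
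output towards the inputs. A $+$ gate copies the flow it receives to both its
inputs, and a $\min$ gate splits it. This is a linear program of size $O(s)$.
Every derivation gives such a flow. Conversely, every such flow is the expected
flow of a random derivation in which each occurrence of a $\min$ gate chooses an
input in proportion to the split. So the flows at the inputs form $\conv(B)$.
\end{proof}

\begin{lemma}\label{lem:upper}
\dOr\ has pure dynamic programs, and hence linear formulations, of size
$O^*((d+2)^{\pw})$ and of size $O^*(\kappa_d^{\tw})$.
\end{lemma}
\begin{proof}
Take a nice decomposition in which each edge is introduced once. A state gives
each vertex of the bag either the symbol $\bot$ (deleted) or a budget in
$\{0,\dots,d\}$. Its entry is the least weight of the forgotten deleted vertices
in a partial solution whose in-degrees on the bag are at most the budgets.
Whether an entry is infinite does not depend on the weights, and we omit such
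entries.

Introducing a vertex or an edge, or forgetting a vertex, takes $O(1)$ gates per
entry. At a join node each vertex is either deleted on both sides or has budgets
$i,j$ with $i+j\le d$. This gives $\kappa_d$ combinations per vertex.
\end{proof}

\subparagraph*{Functions on product spaces.} Expectations are over uniform
distributions, and $\|g\|^2=\E[g^2]$. A function on $\Sigma^k$ has
\emph{degree at most $r$} if it is a sum of functions that each depend on at
most $r$ variables. We use the Efron--Stein decomposition $g=\sum_S g_S$
(see~\cite[Chapter 8]{OD}). The functions $g_S$ are pairwise orthogonal, and
$g_S$ depends only on the variables in $S$. The map $g\mapsto g_S$ is linear,
and $g_S=0$ if $g$ does not depend on some variable in $S$.

We need one further published result. It is Grigoriev's lower bound for
knapsack, with the estimate on $|D_0|$ from~\cite{LRS}, written in $\pm1$
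variables.

\begin{lemma}[{\cite{Grigoriev}, \cite[Section 5]{LRS}}]\label{lem:knapsack}
For every odd $m\ge3$ there is a function $D_0:\{\pm1\}^m\to\R$ with
$\E[D_0]=1$, $\E[D_0(z)(z_1+\dots+z_m)^2]=0$ and $|D_0|\le m^{3/2}$, such that
$\E[D_0\,p^2]\ge0$ for all $p$ of degree at most $m/2$.
\end{lemma}

\section{Optimal Lifting for Semidefinite Programs}\label{sec:lift}

Let $f:\Sigma^k\to[0,1]$ and $q\ge2$. The \emph{pattern matrix} $M_f^q$ has a
row for each $x\in[q]^k$ and a column for each $y\in\Sigma^{[k]\times[q]}$. Its
entries are
\[
M_f^q(x,y)=f(y[x]),\qquad\text{where } y[x]=(y_{1,x_1},\dots,y_{k,x_k}).
\]

\begin{definition}
For $\gamma>0$, a function $D:\Sigma^k\to[-1,1]$ is an
\emph{$(r,\gamma)$-witness} for $f$ if $\E[Df]\le-\gamma$ and $\E[Dg^2]\ge0$ for
all $g$ of degree at most $r$.
\end{definition}

The proof below has the outline of~\cite{LRS}. We test a factorization against
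the witness, replace one factor by the square of a matrix of low degree, and
restrict to a random row. Two choices make it tight and short. We normalize so
that the dimension enters the final error term only once, and we obtain the
matrix of low degree by taking a power.

\begin{theorem}\label{thm:lift}
Suppose that $f$ has an $(r,\gamma)$-witness, and let
$t=\lceil5\gamma^{-1}\log_2(64q^k/\gamma^2)\rceil$. Then
\[
\psd(M_f^q)\ \ge\ \gamma^2\,2^{-k-11}\,(q/t)^{r+1}.
\]
\end{theorem}
\begin{proof}
Let $D$ be the witness, and note that $\gamma\le1$. Take a factorization
$M_f^q(x,y)=\tr(A_xB_y)$ of the least dimension $R\le q^k$.

\emph{Normalization.} Restrict to the range of $\bar A=\E_xA_x$. Replace $A_x$
by $\bar A^{-1/2}A_x\bar A^{-1/2}$ and $B_y$ by $\bar A^{1/2}B_y\bar A^{1/2}$.
Now $\E_xA_x=I$, so $\tr B_y=\E_xf(y[x])\le1$. By Markov's inequality, at least
half of the rows satisfy $\tr A_x\le2R$. Replace $A_x$ by zero in all other
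rows. We then have
\begin{equation}\label{eq:norm}
0\preceq A_x\preceq2R\cdot I\qquad\text{and}\qquad \E_xA_x\preceq I.
\end{equation}
Put $H(y)=\E_x[D(y[x])A_x]$, so that $-I\preceq H(y)\preceq I$. For each row
that was kept, $\E_y[D(y[x])\tr(A_xB_y)]=\E[Df]\le-\gamma$. Therefore
$\E_y\tr(H(y)B_y)\le-\gamma/2$. Since
$\tr(H(y)B_y)\ge\min\{0,\lambda_{\min}(H(y))\}\ge-1$, the matrix $H(y)$ has an
eigenvalue at most $-\gamma/4$ with probability at least $\gamma/4$.

\emph{Taking a power.} Let $F(y)=(I-H(y))^t$ and $N=\E_y\tr(F(y)^2)>0$. We claim
that
\begin{equation}\label{eq:power}
\E_y\tr(F(y)H(y)F(y))\le-\gamma N/8.
\end{equation}
The left side minus the right side equals
$\E_y\sum_\lambda(\lambda+\gamma/8)(1-\lambda)^{2t}$, where $\lambda$ runs over
the eigenvalues of $H(y)$. The positive terms contribute at most
$2R(1+\gamma/8)^{2t}$. The negative terms contribute at most
$-(\gamma^2/32)(1+\gamma/4)^{2t}$. As
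$(1+\gamma/4)/(1+\gamma/8)\ge1+\gamma/9\ge2^{\gamma/9}$, the choice of $t$
gives~\eqref{eq:power}.

\emph{Restriction to a row.} Each term of $H(y)$ depends on one coordinate of
$y$ in each block $\{i\}\times[q]$. So in the entrywise Efron--Stein
decomposition $F=\sum_SF_S$, only sets $S$ with at most $t$ coordinates in each
block occur. For a row $x$, let $F^x$ be the sum of those $F_S$ for which $S$
contains more than $r$ of the coordinates $(i,x_i)$. For a fixed $S$ and a
random $x$, this happens with probability at most $\delta=2^k(t/q)^{r+1}$.
Writing $|\cdot|$ for the Frobenius norm, orthogonality gives
$\E_{x,y}|F^x(y)|^2\le\delta N$.

Let $U=A_x^{1/2}F(y)$ and $U'=A_x^{1/2}F^x(y)$. By~\eqref{eq:norm},
\[
\E_{x,y}|U|^2\le N\qquad\text{and}\qquad\E_{x,y}|U'|^2\le\xi^2N,
\quad\text{where }\xi=\sqrt{2R\delta}.
\]
Fix $x$ and all coordinates of $y$ outside $y[x]$. Each entry of $U-U'$ is then
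a function of $y[x]$ of degree at most $r$. The definition of a witness,
inequality~\eqref{eq:power} and the Cauchy--Schwarz inequality give
\[
0\le\E_{x,y}\big[D(y[x])\,|U-U'|^2\big]\le-\gamma N/8+2\xi N+\xi^2N.
\]
Hence $\xi\ge\gamma/24$, that is, $R\ge\gamma^2/(1152\,\delta)$.
\end{proof}

\begin{corollary}\label{cor:lift}
Fix a non-constant $f:\Sigma^k\to[0,1]$. Let $\rho$ be least such that $f$ is a
sum of squares of functions of degree at most $\rho$. Then, as $q$ grows,
\[
\Omega\big((q/\log q)^{\rho}\big)\le\psd(M_f^q)\le O(q^{\rho}).
\]
\end{corollary}
\begin{proof}
Sums of squares of functions of degree at most $\rho-1$ form a closed convex
cone. Separating $f$ from it gives a $(\rho-1,\gamma)$-witness for some constant
$\gamma>0$, and Theorem~\ref{thm:lift} gives the lower bound.

For the upper bound, write $f=\sum_jg_j^2$ with each $g_j$ of degree at most
$\rho$. Let $a_x$ be the $0/1$ vector of length $\binom k\rho q^\rho$ that lists
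the restrictions of $x$ to $\rho$ positions. Then
$g_j(y[x])=\langle a_x,b_{y,j}\rangle$ for suitable vectors $b_{y,j}$. Take
$A_x=a_xa_x^{\mathsf T}$ and $B_y=\sum_jb_{y,j}b_{y,j}^{\mathsf T}$.
\end{proof}

\section{Lower Bounds for Max-SAT}\label{sec:seth}

\subparagraph*{Overview.} We now construct a sum of functions of bounded arity,
on $k$ variables, that has a witness with $r\approx(1-\epsilon)k$. We start from
Lemma~\ref{lem:knapsack} and let each of its bits be computed from a different
set of $a$ variables. A set of $(1-\epsilon)k$ variables contains only a small
fraction of these sets. The difficulty is that a function of degree
$(1-\epsilon)k$ is a sum of many terms, and two of its terms may together see
all the variables. The following gadget handles these cross terms.

\subparagraph*{Bit gadget.} We view functions on $\Omega^a$ as a Euclidean space
with inner product $\E[uv]$. Let $\mathcal V$ be the subspace of functions of
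degree at most $a-1$.

\begin{lemma}\label{lem:gadget}
For all $a\ge2$ and $0<\eta<1$ there are a finite set $\Omega$, a function
$h:\Omega^a\to\{\pm1\}$ with $\E[h]=0$, and an orthogonal involution $J$ on the
functions on $\Omega^a$, such that
\begin{enumerate}
\item $J(hu)=-h\,J(u)$ for all $u$, and
\item $\|\frac12(I-J)v\|\le\eta\|v\|$ for all $v\in\mathcal V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\ell$ with $a2^{-\ell/2}\le\eta$. Let
$\Omega=\mathbb F_2^\ell\times\mathbb F_2$ and
\[
h\big((s_1,b_1),\dots,(s_a,b_a)\big)=(-1)^{\sum_{i<j}\langle s_i,s_j\rangle+\sum_ib_i}.
\]
Suppose that $u$ does not depend on argument $i$ and $v$ does not depend on
argument $j$. If $i=j$, averaging over $b_i$ gives $\E[huv]=0$. If $i\ne j$, fix
all other arguments. Then $h$ is $(-1)^{\langle s_i,s_j\rangle}$ times a sign
depending on argument $i$ and a sign depending on argument $j$. The Hadamard
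matrix has spectral norm $2^{\ell/2}$. Using this, and Cauchy--Schwarz over the
fixed arguments, we get $|\E[huv]|\le2^{-\ell/2}\|u\|\|v\|$.

Grouping Efron--Stein components writes any member of $\mathcal V$ as an
orthogonal sum of $a$ functions, each missing an argument. It follows that
$|\E[huv]|\le\eta\|u\|\|v\|$ for all $u,v\in\mathcal V$.

Take an orthonormal basis $(v_i)$ of $\mathcal V$ that diagonalizes the
symmetric form $\E[huv]$. Its eigenvalues satisfy $|\lambda_i|\le\eta$. The
functions $v_i(1\pm h)/2$ are pairwise orthogonal and have squared norms
$(1\pm\lambda_i)/2$. Let $e_i^\pm$ be their normalizations. Extend the $e_i^+$
to an orthonormal basis of the functions supported on $\{h=1\}$, and the $e_i^-$
to one of the functions supported on $\{h=-1\}$. The two bases have the same
size because $\E[h]=0$.

Let $J$ exchange $e_i^+$ and $e_i^-$ for all $i$. The first property is
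immediate. For the second, note that
\[
\tfrac12(I-J)v_i=\frac{\sqrt{1+\lambda_i}-\sqrt{1-\lambda_i}}{2}\cdot\frac{e_i^+-e_i^-}{\sqrt2}.
\]
These vectors are pairwise orthogonal and have norm at most
$|\lambda_i|\le\eta$.
\end{proof}

\begin{lemma}\label{lem:amplify}
Let $0<\epsilon<1$, $a=\lceil2/\epsilon\rceil$ and $k\ge2a$. There are a finite
set $\Sigma$ and a function $f:\Sigma^k\to[0,1]$ of degree at most $2a$ that has
an $(r,\gamma)$-witness with $r=\lfloor(1-\epsilon)k\rfloor$ and
$\gamma=1/(2k^{4a})$.
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the family of all $a$-subsets of $[k]$, with one removed if
necessary to make $m=|\mathcal W|$ odd. Then $3\le m\le k^a$. A set of size at
most $r$ contains at most $(1-\epsilon)^a(m+1)\le m/2$ members of $\mathcal W$.

Take $D_0$ from Lemma~\ref{lem:knapsack}. Let $\theta=1/(6m^3)$, and take
$\Omega,h,J$ from Lemma~\ref{lem:gadget} with $\eta=\theta/(2^km)$. Put
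$\Sigma=\Omega^{\mathcal W}$, so that a point of $\Sigma^k$ is an array
$(\omega_{i,w})_{i\in[k],w\in\mathcal W}$. Define
$z_w=h((\omega_{i,w})_{i\in w})$. These signs use disjoint coordinates, so
$z=(z_w)$ is uniform on $\{\pm1\}^{\mathcal W}$. Set
\[
f=\frac{(\sum_wz_w)^2-1}{m^2},\qquad D=\frac{D_0(z)+\frac1{2m}}{m^2}.
\]
Since $m$ is odd, $0\le f\le1$. Also $f$ has degree at most $2a$, and $|D|\le1$.
We have
\[
m^4\,\E[Df]=-1+\frac{m-1}{2m}\le-\frac12,
\]
so $\E[Df]\le-\gamma$. It remains to prove that every $g$ of degree at most $r$
satisfies
\begin{equation}\label{eq:almost}
\E[D_0(z)g^2]\ge-\|g\|^2/(2m).
\end{equation}

\emph{A space on which $D_0(z)$ is nonnegative.} Let $J_w$ act as $J$ on the
coordinates $(\omega_{i,w})_{i\in w}$, for each setting of the other
coordinates. The $J_w$ are commuting orthogonal involutions. Multiplication by
$z_w$ anticommutes with $J_w$ and commutes with every other $J_{w'}$. Let
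$\mathcal H$ be the space of functions fixed by all $J_w$. For
$S\subseteq\mathcal W$ write $z_S=\prod_{w\in S}z_w$. Then $z_S\mathcal H$ is
the joint eigenspace on which $J_w=-1$ exactly for $w\in S$. In particular,
$\E[z_S\phi\psi]=0$ whenever $\phi,\psi\in\mathcal H$ and $S\ne\emptyset$.

Let $\mathcal L$ be the sum of the spaces $z_S\mathcal H$ with $|S|\le m/2$, and
let $(\phi_j)$ be an orthonormal basis of $\mathcal H$. Every $g'\in\mathcal L$
has the form $\sum_jp_j(z)\phi_j$ with polynomials $p_j$ of degree at most
$m/2$. Expanding $D_0p_jp_{j'}$ into monomials gives
\begin{equation}\label{eq:exact}
\E[D_0(z)g'^2]=\sum_{j,j'}\E\big[(D_0p_jp_{j'})(z)\,\phi_j\phi_{j'}\big]
=\sum_j\E[D_0p_j^2]\ge0.
\end{equation}

\emph{Functions of degree $r$ are close to this space.} Write
$g=\sum_{|T|\le r}g_T$ in the Efron--Stein decomposition over $\Sigma^k$. If
$w\not\subseteq T$, then $g_T$ misses one of the $a$ coordinates on which $J_w$
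acts. Lemma~\ref{lem:gadget}, applied for each setting of the other coordinates,
gives $\|\frac12(I-J_w)g_T\|\le\eta\|g_T\|$. Put
\[
g'_T=\prod_{w\not\subseteq T}\tfrac12(I+J_w)\ g_T .
\]
The factors are orthogonal projections, so $\|g_T-g'_T\|\le m\eta\|g_T\|$. The
function $g'_T$ is fixed by all $J_w$ with $w\not\subseteq T$. At most $m/2$
members of $\mathcal W$ lie inside $T$, so $g'_T\in\mathcal L$.

Thus $g'=\sum_Tg'_T$ lies in $\mathcal L$, and
$\|g-g'\|\le2^km\eta\|g\|=\theta\|g\|$. By~\eqref{eq:exact} and Cauchy--Schwarz,
$\E[D_0(z)g^2]\ge-m^{3/2}(2\theta+\theta^2)\|g\|^2$. This
implies~\eqref{eq:almost}.
\end{proof}

\subparagraph*{Patterns.} Let $C$ be a finite set. A \emph{pattern} on $C^n$
assigns values in $C$ to a nonempty subset of the $n$ positions. Its
\emph{length} is the size of that subset. For a family $\mathcal A$ of patterns
and $\sigma\in C^n$, the vector $\iota(\sigma)\in\{0,1\}^{\mathcal A}$ records
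which patterns agree with $\sigma$. Let
$Q(\mathcal A)=\conv\{\iota(\sigma):\sigma\in C^n\}$.

When $|C|=2$, patterns are negations of clauses. Then $Q(\mathcal A)$ is, up to
complementing coordinates, the polytope of weighted \textsc{Max-SAT} on those
clauses. Listing all assignments shows that $\xc(Q(\mathcal A))\le|C|^n$.

\begin{theorem}\label{thm:seth}
Fix $C$ with $c=|C|\ge2$, and fix $\epsilon>0$. For infinitely many $n$ there is
an explicit family $\mathcal A$ of $n^{O(1)}$ patterns on $C^n$, each of length
$O(\log n)$, such that $\sxc(Q(\mathcal A))\ge c^{(1-\epsilon)n}$.
\end{theorem}
\begin{proof}
It suffices to prove the bound $c^{(1-3\epsilon)n}$ for small $\epsilon$. Let
$k$ be large, and take $a,f,r,\gamma$ from Lemma~\ref{lem:amplify}. Let $q=c^p$
be the least power of $c$ that is at least $k^{(4a+2)/\epsilon}$, and let
$n=kp$. Split the positions into $k$ blocks of size $p=O(\log k)$, which
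identifies $C^n$ with $[q]^k$. Let $\mathcal A$ consist of all assignments to
$2a$ blocks. Then $|\mathcal A|\le(kq)^{2a}=n^{O(1)}$.

For each $y$, the function $x\mapsto f(y[x])$ is nonnegative and is a sum of
functions of $2a$ blocks. It is therefore a linear function of $\iota(x)$. By
Lemma~\ref{lem:factor}, $\sxc(Q(\mathcal A))\ge\psd(M_f^q)-1$.

In Theorem~\ref{thm:lift} we have $t=O(k^{4a+1}\log k)\le q^{\epsilon}$ and
$r+1\ge(1-\epsilon)k$. Hence
$\psd(M_f^q)\ge2^{-O(k)}q^{(1-\epsilon)^2k}$. Since $q$ grows with $k$, this
exceeds $q^{(1-3\epsilon)k}+1$ for large $k$.
\end{proof}

\subparagraph*{Bounded width.} For linear programs there is a direct argument,
which also allows patterns of constant length. It extends the induction of
Kaibel and Weltge~\cite{KW} to larger alphabets. We will use it in
Section~\ref{sec:tw}.

\begin{lemma}\label{lem:lp}
Let $k\ge2$. For $x\in[q_1]\times\dots\times[q_k]$, form the $0/1$ vector that
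records the value of $(x_i,x_j)$ for every pair $i<j$. The convex hull $Q$ of
these vectors satisfies $\xc(Q)+1\ge\prod_i(q_i/2)$.
\end{lemma}
\begin{proof}
For $Y=(Y_1,\dots,Y_k)$ with $Y_i\subseteq[q_i]$, let $b(x,Y)$ be the number of
$i$ with $x_i\notin Y_i$. Apply Lemma~\ref{lem:factor} to the matrix
$(b(x,Y)-1)^2$. Call a pair $(x,Y)$ \emph{good} if $b=0$. Call a rectangle
$\mathcal X\times\mathcal Y$ \emph{valid} if it has no pair with $b=1$. The
supports of the rank-one terms are valid rectangles, and they cover all
$\prod_iq_i2^{q_i-1}$ good pairs. So it suffices to show that a valid rectangle
has at most $\prod_i2^{q_i}$ good pairs. We use induction on $k$, starting with
the trivial case $k=0$.

For $T\subseteq[q_k]$ let
\[
\mathcal X_T=\{x':(x',u)\in\mathcal X\text{ for some }u\in T\},\qquad
\mathcal Y_T=\{Y':(Y',U)\in\mathcal Y\text{ for some }U\supseteq T\}.
\]
Each $\mathcal X_T\times\mathcal Y_T$ is valid. Fix a good pair $(x',Y')$ on the
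first $k-1$ coordinates. Let $S=\{u:(x',u)\in\mathcal X\}$ and
$\mathcal U=\{U:(Y',U)\in\mathcal Y\}$. Validity gives $S\subseteq U$ for every
$U\in\mathcal U$. Hence the sets $T=(U\setminus S)\cup\{u\}$ are distinct for
distinct $(u,U)\in S\times\mathcal U$. Each of them satisfies
$(x',Y')\in\mathcal X_T\times\mathcal Y_T$. So $\mathcal X\times\mathcal Y$ has
no more good pairs than the $2^{q_k}$ rectangles
$\mathcal X_T\times\mathcal Y_T$ have in total.
\end{proof}

Taking every $q_i=2^p$ gives the following.

\begin{corollary}
Let $n\ge2p$ be a multiple of $p$. Every linear formulation of weighted
\textsc{Max-SAT} on all clauses of width $2p$ over $n$ variables has size at
least $2^{(1-1/p)n}-1$.
\end{corollary}

\section{Lower Bound for Pathwidth}\label{sec:pw}

\subparagraph*{Overview.} From now on $C=\{0,\dots,d,\bot\}$. As
in~\cite{HKLOS}, a single vertex carries one symbol of $C$ across a bag: it is
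either deleted, or its capacity is divided between the two sides. Weights let us
insist that no capacity is wasted. We first describe the construction as a
constraint network and then turn the network into a graph. The same construction
will serve for treewidth.

\subparagraph*{Networks.} A \emph{network} has variables, constraints and
junctions. Each variable has a domain of constant size, at least two. Each
constraint is a relation on a constant number of variables. A \emph{junction} is
a set of two or three variables with domain $C$. It is satisfied if all its
variables equal $\bot$, or if all are numbers and their sum is $d$. A
\emph{solution} satisfies all constraints and junctions.

The \emph{graph of the network} has the variables and junctions as nodes. Two
variables are adjacent if they share a constraint, and a junction is adjacent to
its variables.

\begin{lemma}\label{lem:network}
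For every network with at least one solution there is a graph $G$ of linear
size, with positive vertex weights, that has the following properties.
\begin{enumerate}
\item The minimum-weight deletion sets of $G$ correspond bijectively to the
solutions. For each variable $s$ and value $u$, the graph has a vertex $s^u$
that is deleted exactly when $s\ne u$.
\item If the graph of the network has a path or tree decomposition with at most
$n$ junctions and $O(1)$ variables per bag, then $G$ has a decomposition of the
same kind of width $n+O(1)$.
\end{enumerate}
For $d=1$, the same holds with dominating sets in place of deletion sets.
\end{lemma}
\begin{proof}
For each variable $s$ with domain $C$, add $d+1$ Boolean variables, called its
\emph{load bits}. Add a constraint saying that exactly the first $s$ of them
equal $1$, where $\bot$ counts as $d+1$. Now build $G$ as follows.
\begin{enumerate}
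\item For each variable $s$, make a clique with one vertex $s^u$ per value.
\item For each constraint, make a clique with one vertex per allowed tuple. Join
the vertex of a tuple to every $s^u$ that it contradicts.
\item Call the vertices made so far \emph{selectors}, and saturate each of them.
\item For each junction, make a vertex $v$. Join it to $\beta^1$ for every load
bit $\beta$ of a variable of the junction.
\end{enumerate}
Let $\chi$ be the incidence vector of a deletion set. We minimize four linear
functions of $\chi$ in lexicographic order. In each step we give a lower bound
and describe the case of equality, assuming equality in the earlier steps.

(i) The number of deleted vertices in saturation gadgets is at least $0$. With
equality, the kept selectors are independent, and their edges to kept junction
vertices point to those vertices.

(ii) The number of deleted selectors is at least the number of selectors minus
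the number of selector cliques. With equality, one vertex is kept in each
clique. The kept vertices then describe an assignment that satisfies all
constraints.

(iii) Take the sum of $\chi(v)+\chi(s^\bot)$ over all junction vertices $v$ and
all variables $s$ of the junction. If $s=\bot$, then $v$ has $d+1$ kept selector
neighbors and must be deleted. So each term is at least $1$. With equality,
either $v$ is deleted and all its variables equal $\bot$, or $v$ is kept and
none of them does.

(iv) For a junction with variables $s_1,\dots,s_b$, take
$d\,\chi(s_1^\bot)+\sum_{j=1}^b\sum_{i=0}^di\,\chi(s_j^i)$, and sum over all
junctions. Up to an additive constant, this term is $0$ if the junction vertex
is deleted and $d-\sum_js_j$ if it is kept. The latter is nonnegative, because
the vertex receives $\sum_js_j$ edges. With equality, all junctions are
satisfied.

Conversely, every solution determines a unique set with equality in all four
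steps. This is a deletion set: the kept selectors are independent, and each kept
junction vertex receives exactly $d$ edges. The four functions have nonnegative
coefficients, and every vertex occurs in one of them. Combining them with
rapidly decreasing positive multipliers gives the required weights.

For the width, replace each junction in the bags by its vertex. Replace each
variable by its clique, the cliques of its load bits and their constraint, and
the attached saturation gadgets. This is $O(1)$ vertices per variable. The
variables of each remaining constraint lie in a common bag. Insert a copy of
that bag next to it, and add the $O(1)$ vertices made for the constraint.

For dominating sets, read ``deleted'' as ``chosen''. Replace the load bits of
$s$ by one bit $\beta_s$, which equals $1$ exactly when $s=1$. Omit the
saturation gadgets, and join each junction vertex $v$ to $\beta_s^0$ for each of
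its variables $s$. A \emph{guard} on two vertices is a new vertex adjacent to
just those two. Put a guard on the ends of each edge between selectors, and on
each pair $v,s^\bot$ with $s$ a variable of the junction $v$.

In step (i), count the chosen guards. If there are none, every guarded pair
contains a chosen vertex, so steps (ii) and (iii) work as before. In step (iv),
use $\chi(v)+\sum_s\chi(\beta_s^0)$. This is at least $1$ because $v$ is
dominated, with equality exactly when the junction is satisfied. The set given
by a solution is dominating, since each selector has a selector neighbor and one
of the two is chosen. The guards add $O(1)$ to the width.
\end{proof}

\subparagraph*{Global construction.} Call $\sigma^0,\sigma^1,\sigma^2\in C^n$
\emph{compatible} if at every position their three values satisfy a junction.
There are $\kappa_d^n$ compatible triples, and any two members of a triple
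determine the third. For a family $\mathcal A$ of patterns, let
\begin{align*}
\mathcal Z_1&=\{\iota(\sigma):\sigma\in C^n\},\\
\mathcal Z_3&=\{(\iota(\sigma^0),\iota(\sigma^1),\iota(\sigma^2)):
\sigma^0,\sigma^1,\sigma^2\text{ compatible}\}.
\end{align*}

\begin{lemma}\label{lem:global}
Let $\mathcal A$ be a family of patterns on $C^n$ of total length $L$ that uses
every position. There are graphs $G_1,G_3$ with $O(L)$ vertices and positive
weights, such that $\pw(G_1)\le n+O(1)$ and $\tw(G_3)\le n+O(1)$. The incidence
vectors of their minimum-weight deletion sets, restricted to suitable
coordinates, form exactly $\mathcal Z_1$ and $\mathcal Z_3$ respectively. For
$d=1$, the same holds for dominating sets.
\end{lemma}
\begin{proof}
List the pairs $(\alpha,i)$ in which the pattern $\alpha$ assigns position $i$,
one pattern after another. For the $e$-th pair, make variables $s_e,s'_e$ with
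domain $C$ and a Boolean variable $u_e$. Add the following conditions.
\begin{enumerate}
\item $s'_e=\bot$ if $s_e=\bot$, and $s'_e=d-s_e$ otherwise.
\item $u_e=1$ exactly when $s_e=\alpha(i)$ and $u_{e-1}=1$. The condition on
$u_{e-1}$ is dropped for the first pair of $\alpha$.
\item If $e<e'$ are consecutive occurrences of the same position, then
$\{s'_e,s_{e'}\}$ is a junction.
\end{enumerate}
The junctions say that all $s_e$ belonging to position $i$ have a common value
$\sigma_i$. So the solutions correspond to the assignments $\sigma\in C^n$. The
last variable $u_e$ of a pattern $\alpha$ equals $\iota(\sigma)_\alpha$, and its
vertex $u_e^0$ is deleted exactly when this value is $1$.

Let the $e$-th bag contain $s_e,s'_e,u_e,u_{e-1}$ and all junctions
$\{s'_{e_1},s_{e_2}\}$ with $e_1\le e\le e_2$. This is a path decomposition with
at most $n+1$ junctions per bag. Lemma~\ref{lem:network} gives $G_1$.

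For $G_3$, take three copies of this network, called \emph{branches}. For each
position, add a junction on its first variable $s_e$ in the three branches. Put
these $n$ junctions in a central bag, adjacent to the first bag of each branch.
In each branch, keep the new junction of a position in all bags up to the first
occurrence of that position. Each bag still has at most $n+1$ junctions, and
Lemma~\ref{lem:network} applies again.
\end{proof}

\begin{theorem}\label{thm:pw}
Fix $d\ge0$ and $\epsilon>0$. For infinitely many $n$ there is an explicit graph
$G$ with $n^{O(1)}$ vertices and pathwidth at most $n+O(1)$ such that
\[
\sxc(P_d(G))\ge(d+2)^{(1-\epsilon)n}.
\]
Consequently, \dOr\ has semidefinite programs, linear programs or pure dynamic
programs of size $O^*(c^{\pw})$ if and only if $c\ge d+2$.
\end{theorem}
\begin{proof}
Take $\mathcal A$ from Theorem~\ref{thm:seth} and $G=G_1$ from
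Lemma~\ref{lem:global}. The minimum-weight deletion sets span a face of
$P_d(G)$, and this face projects onto $Q(\mathcal A)$. This proves the bound.
The last statement follows from $\sxc\le\xc$ and Lemmas~\ref{lem:dplp}
and~\ref{lem:upper}.
\end{proof}

\begin{corollary}
For semidefinite and for linear formulations, the optimal base on pathwidth is
$2$ for \textsc{Vertex Cover}, \textsc{Independent Set} and \textsc{Max Cut},
and $3$ for \textsc{PseudoForest Deletion} and \textsc{Dominating Set}. The base
$3$ for \textsc{Dominating Set} is also optimal for pure dynamic programs.
\end{corollary}
\begin{proof}
The cases $d=0$ and $d=1$ of Theorem~\ref{thm:pw} give \textsc{Vertex Cover} and
\textsc{PseudoForest Deletion}. Complementing coordinates gives
\textsc{Independent Set}. For \textsc{Dominating Set}, use the last statement of
Lemma~\ref{lem:global}, and note that Lemma~\ref{lem:dplp} holds for any family
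closed under supersets.

For \textsc{Max Cut}, add to $G$ a vertex $o$ adjacent to all others. On the cut
polytope, the inequality $\chi(uv)\le\chi(ou)+\chi(ov)$ is valid for each edge
$uv$ of $G$. It is strict at a cut exactly when both $u$ and $v$ are separated
from $o$. So the face on which all these inequalities are tight projects onto
the independent set polytope of $G$. The upper bounds come from the standard
dynamic programs (see~\cite{AN,KK}).
\end{proof}

\section{Lower Bounds for Treewidth}\label{sec:tw}

We now use the graph $G_3$. Its central bag forces a program to deal with
compatible triples of states. The next proof is a rectangle argument in the
tradition of Jerrum and Snir~\cite{JS}; related arguments for treewidth appear
in~\cite{Korhonen,KPR}.

\begin{theorem}\label{thm:tw}
Fix $d\ge0$. For every $n\ge2$ there is a graph with $O(n^2)$ vertices and
treewidth at most $n+O(1)$ on which every pure dynamic program for \dOr\ has at
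least $\kappa_d^n$ gates. Thus the optimal base of pure dynamic programs on
treewidth is exactly $\kappa_d=\binom{d+2}{2}+1$.
\end{theorem}
\begin{proof}
Let $\mathcal A$ consist of all patterns of length two. Take $G_3$ and its
positive weights from Lemma~\ref{lem:global}, and consider a pure dynamic
program for $G_3$.

Evaluate the circuit on these weights. At each $\min$ gate, remove an input
whose value is larger than that of the gate. The output now produces exactly the
minimum-weight vectors among those it produced before. By Lemma~\ref{lem:dplp},
and because the weights are positive, their convex hull is the convex hull of
the minimum-weight deletion sets. The produced vectors are integral, and the
only integer points of a $0/1$ polytope are its vertices. So the produced
vectors are exactly the incidence vectors of these deletion sets. Replace by $0$
all inputs outside the coordinates named in Lemma~\ref{lem:global}. The circuit
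now produces exactly $\mathcal Z_3$.

A \emph{slot} is a branch together with a pair of positions. Each coordinate
belongs to one slot, and each vector of $\mathcal Z_3$ has exactly one $1$ in
every slot. Suppose that a gate $g$ occurs in a derivation of
$z\in\mathcal Z_3$. Write $z=x+y$, where $x$ is the part produced at this
occurrence. Then $x'+y\in\mathcal Z_3$ for every $x'$ produced at $g$. Hence all
vectors produced at $g$ occupy the same set $U_g$ of slots, namely those on
which $y$ vanishes. At a $\min$ gate the inputs have this same set. At a $+$
gate their sets partition it.

A \emph{star} is the set of all slots of one branch that contain a given
position. Call a set of slots \emph{large} if it contains stars from two
different branches. We need two observations.
\begin{enumerate}
\item The complement of a large set is not large. Indeed, there are only three
branches, and any two stars of one branch intersect.
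\item Two vectors of $\mathcal Z_3$ that agree outside a set $U$ that is not
large are equal. Indeed, in at least two branches every position lies in a slot
outside $U$. So the assignments of these two branches agree, and they determine
the third.
\end{enumerate}

For each $z\in\mathcal Z_3$ fix a derivation. The set of the output gate is
large, and the set of an input is not. Descending through gates with large sets,
we reach a $+$ gate $g$ with inputs $g_1,g_2$ such that $U_g$ is large and
$U_{g_1},U_{g_2}$ are not. Assign $z$ to $g$, and write $z=x_1+x_2+y$ with $x_i$
produced at $g_i$.

Suppose that $z'=x_1'+x_2'+y'$ is assigned to the same gate. The four vectors
\[
x_1+x_2+y,\qquad x_1'+x_2+y,\qquad x_1'+x_2'+y,\qquad x_1'+x_2'+y'
\]
all lie in $\mathcal Z_3$. Consecutive ones differ only within $U_{g_1}$, within
$U_{g_2}$, and within the complement of $U_g$, respectively. None of these sets
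is large, so $z=z'$. Hence the circuit has at least $|\mathcal Z_3|=\kappa_d^n$
gates. Lemma~\ref{lem:upper} gives the matching upper bound.
\end{proof}

\begin{corollary}
For \textsc{PseudoForest Deletion} and \textsc{Dominating Set}, the optimal base
of pure dynamic programs on treewidth is exactly $4$.
\end{corollary}
\begin{proof}
We have $\kappa_1=4$, and the proof above applies to dominating sets by
Lemma~\ref{lem:global}. The upper bound for \textsc{Dominating Set} is the
algorithm of Alber and Niedermeier~\cite{AN}, with the weight of a vertex added
when it is forgotten.
\end{proof}

For linear programs we use the junctions to share values between pairs of
branches. The way of doing so is adapted from the construction of two
simultaneous matrix products by Cohn, Kleinberg, Szegedy and Umans~\cite{CKSU}.

\begin{theorem}\label{thm:twlp}
Let $d\ge2$. If \dOr\ has linear formulations of size $O^*(c^{\tw})$, then
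$c\ge2^{1/3}(d-1)$. In particular, $c>d+2$ when $d\ge13$.
\end{theorem}
\begin{proof}
Fix $p$, let $k$ be large, and let $n=3pk$. Split the positions into $k$
\emph{bundles}, each consisting of $p$ \emph{groups} of three positions. Let
$\mathcal A$ contain all assignments to two bundles. The graph $G_3$ has
$O(n^2)$ vertices, and a face of $P_d(G_3)$ projects onto $\conv(\mathcal Z_3)$.

Index both the branches and the positions of each group by $\mathbb Z_3$.
Require that in every group, branch $\beta$ has the value $0$ at position
$\beta$ or at position $\beta+1$, and has values in $\{1,\dots,d-1\}$ at the
other two positions. This sets some pattern coordinates to zero, so it defines a
face of $\conv(\mathcal Z_3)$.

Consider one group. Two branches cannot have $0$ at the same position, since the
third would then have the value $d$. So there is a common $\tau\in\{0,1\}$ such
that each branch $\beta$ has its zero at position $\beta+\tau$. At that
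position, branches $\beta+1$ and $\beta+2$ have values $v_\beta$ and
$d-v_\beta$. All choices of $\tau$ and of $v_0,v_1,v_2\in\{1,\dots,d-1\}$ occur,
independently in all groups. Every branch determines $\tau$, and every branch
other than $\beta$ determines $v_\beta$.

For each bundle define three variables. The variable $X_0$ lists the pairs
$(\tau,v_0)$ of its groups, $X_1$ lists the values $v_1$, and $X_2$ lists the
values $v_2$. The product of their domain sizes is $(2(d-1)^3)^p$. Any two of
these $3k$ variables are determined by the values of a single branch on two
bundles. So the face has a linear map onto the polytope of Lemma~\ref{lem:lp},
and
\[
\xc(P_d(G_3))+1\ge\left(\frac{(2(d-1)^3)^p}{8}\right)^{k}
=\big(2^{1/3-1/p}(d-1)\big)^n.
\]
Since $\tw(G_3)\le n+O(1)$ and $p$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
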